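\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\mH}{\mathscr H}
\newcommand{\mL}{\mathscr L}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A characterization of the spectrum of Schr\"odinger operators
with periodic matrix potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We describe all subsets of the real line which are spectra of
operators $-y''+Vy$ with a periodic Hermitian matrix potential
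$V\in L^2_{loc}$, of any size and any period. For scalar potentials the answer
is due to Marchenko and Ostrovskii, and it imposes an arithmetic condition on
every gap. For systems these conditions disappear. We prove: 1) every finite gap
set is the spectrum of a real symmetric $2\times2$ potential; 2) a set with
infinitely many gaps, which is not a scalar spectrum, is a matrix spectrum if
and only if its gap lengths are square summable, its gap centres have the form
$(\omega n)^2+a+O(1/n)+\ell^1$, and $a$ is larger than a constant given by the
Martin function of the set; 3) real symmetric potentials of size four produce
all these spectra, and those of size three do not. The proof uses the averaged
quasimomentum and conformal mappings onto combs for which one endpoint of each
gap is prescribed.
\end{abstract}

\section{Introduction and main results}

Let $\mH_N(T)$ denote the space of $T$-periodic Hermitian $N\times N$ matrix
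functions on $\R$ with $\|V\|^2=\frac1T\int_0^T\Tr V^2(t)\,dt<\infty$. We call
$V$ real if its values are real symmetric matrices. Put
\[
\hat V(\nu)=\frac1T\int_0^TV(t)e^{-2i\nu t}dt,\quad \nu\in\frac\pi T\Z,
\qquad V^0=\hat V(0).
\]
By Floquet theory, the spectrum $\sigma(V)$ of the operator $\mL y=-y''+Vy$ in
$L^2(\R)^N$ is a {\it band set}. This means a set
\begin{equation}\label{band}
\Sigma=[\lambda_0,\infty)\setminus\bigcup_{j=1}^{N_G}\gamma_j,\qquad
\gamma_j=(c_j-r_j,c_j+r_j),\quad r_j>0,\quad 0\le N_G\le\infty,
\end{equation}
where $\lambda_0<c_1-r_1<c_1+r_1<c_2-r_2<\dots$, and $c_j\to\infty$ if
$N_G=\infty$. Which band sets occur?

For $N=1$ this was answered by Marchenko and Ostrovskii [MO]. A scalar spectrum
comes from a conformal mapping onto a comb whose slits stand on an arithmetic
progression. Thus each gap carries only one free parameter. One may take the
length of the gap as this parameter, and the lengths then determine the
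positions, see Garnett and Trubowitz [GT] and Korotyaev [K1]. The $2\times2$
Dirac operator was treated by Misyura [Mi] and Korotyaev [K2].

For $N\ge2$ the known results concern mostly the direct problem and uniqueness,
see [YS], [Ca], [CGHL]. Maksudov and Veliev [MV] (see also [Ve]) found
conditions under which $N_G<\infty$. Chelkak and Korotyaev [CK1] constructed
the averaged quasimomentum and proved trace formulas for it. They also obtained
the asymptotics of the gaps when the eigenvalues of $V^0$ are distinct.
Gesztesy and Sakhnovich [GS] constructed matrix potentials with a given finite
gap spectrum, but these are in general not periodic. Spectral data have been
characterized for the matrix problem on a finite interval [CK2]; see [KZ] for a
recent review. We are not aware of a characterization of the periodic spectra
for any $N\ge2$.

Our goal is to give such a characterization, with the period left free. It needs
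two definitions. Let $\omega>0$ and $a\in\R$. A band set with $N_G=\infty$ has
{\it type} $(\omega,a)$ if there are strictly increasing numbers
$\nu_j\in\omega\N$, defined for large $j$, such that
\begin{equation}\label{type}
\sum r_j^2<\infty,\qquad c_j=\nu_j^2+a+d_j,\qquad d_j=O(1/\nu_j)+\ell^1 .
\end{equation}
The last condition means that $(d_j)$ is the sum of a sequence $O(1/\nu_j)$ and
an absolutely summable sequence. Next, let $M_\Sigma$ be the Martin function of
$\Sigma$. It is positive and harmonic in $\C\setminus\Sigma$, vanishes on
$\Sigma$, is symmetric with respect to $\R$, and satisfies
$M_\Sigma(\lambda)\sim|\lambda|^{1/2}$ as $\lambda\to-\infty$. If $N_G<\infty$
or \eqref{type} holds, then the constant
\begin{equation}\label{robin}
a_\Sigma=\lambda_0+\frac2\pi\int_{\lambda_0}^\infty
\frac{M_\Sigma(\lambda)\,d\lambda}{\sqrt{\lambda-\lambda_0}}
\end{equation}
is finite, and
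$M_\Sigma(\lambda)=|\lambda|^{1/2}+\frac12(a_\Sigma+o(1))|\lambda|^{-1/2}$ as
$\lambda\to-\infty$. This is the analogue of the Robin constant studied by
Eichinger and Luki\'c [EL]. Our main result is the following.

\begin{theorem}\label{T1}
A band set $\Sigma$ equals $\sigma(V)$ for some $N\ge1$, $T>0$ and
$V\in\mH_N(T)$ if and only if at least one of the following conditions holds:

\noindent i) $\Sigma$ has finitely many gaps;

\noindent ii) $\Sigma$ has type $(\omega,a)$ for some $\omega>0$ and some
$a>a_\Sigma$;

\noindent iii) $\Sigma$ is the spectrum of a scalar periodic potential.
\end{theorem}

\noindent{\bf Remark.} 1) The sets in iii) are described in [MO], see Sect.~3.
They belong to the boundary case $a=a_\Sigma$.

\noindent 2) In case ii) the positions and the lengths of the gaps are
independent of each other. The asymptotics \eqref{type} and one inequality
replace the infinitely many equations of the scalar theory.

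\noindent 3) The inequality is a real restriction. Let
$\Sigma=[0,\infty)\setminus\bigcup_{j\ge j_0}(j^2+a-r_j,j^2+a+r_j)$ with
$r_j>0$ and $(r_j)\in\ell^2$. If $a>0$, then $\Sigma$ is a spectrum for all
large $j_0$. If $a\le0$, then it is never a spectrum.

\noindent 4) In case ii) we construct a potential whose period is a multiple of
$\pi/\omega$. We do not determine the least possible period.

\medskip
The next theorem shows that no new spectra appear beyond size four.

\begin{theorem}\label{T2}
i) Each set described in Theorem \ref{T1} is the spectrum of a real periodic
potential of size $N$, for every $N\ge4$.

\noindent ii) The same is true for every $N\ge2$ if $N_G<\infty$, or if
condition ii) of Theorem \ref{T1} holds with $d_j=O(1/\nu_j)$.

\noindent iii) Some of the sets described in Theorem \ref{T1} are not spectra
of any real periodic potential of size $N\le3$.
\end{theorem}

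Sparse gaps can be placed anywhere.

\begin{corollary}\label{C3}
Let $\Sigma$ be a band set with $\sum r_j^2<\infty$ and $c_{j+1}\ge c_j^3$ for
all large $j$. Then $\Sigma$ is the spectrum of a real periodic $2\times2$
potential.
\end{corollary}

The necessity in Theorem \ref{T1} follows from a more precise statement, in
which $V^0$ may have multiple eigenvalues.

\begin{theorem}\label{T4}
Let $V\in\mH_N(T)$ and $a=\frac1N\Tr V^0$. Suppose that $\Sigma=\sigma(V)$ has
infinitely many gaps. Then:

\noindent i) The eigenvalues of $V^0$, counted with multiplicity, are symmetric
about $a$, and $\Sigma$ has type $(\pi/T,a)$.

\noindent ii) If $V^0=aI$, then $d_j=O(1/\nu_j)$. If $V$ is real and the
eigenvalues of $V^0$ are distinct, then $(d_j)\in\ell^1$.

\noindent iii) We have $a\ge a_\Sigma$. If $a=a_\Sigma$, then $\Sigma$ is the
spectrum of a scalar periodic potential.
\end{theorem}

\noindent{\bf Remark.} The symmetry in i) goes back to [MV] and
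[CK1, Corollary 1.3]. Part iii) is a consequence of the trace formula of [CK1].
For scalar potentials the inequality is contained in [EL].

\medskip
The main work lies in the sufficiency. If a periodic Dirac operator has
spectrum $S$, then its square is a $2\times2$ Schr\"odinger operator with
spectrum $\{z^2:z\in S\}$. A gap of the square is the intersection of the
images of two gaps of $S$, one on each side of the origin. We let each of them
produce one endpoint. Hence we need a comb with slits on a lattice, for which
the left endpoint of every gap is prescribed. We obtain it from a fixed point
theorem and a comparison principle for combs. This construction handles the
term $O(1/\nu_j)$ in \eqref{type}. The $\ell^1$ term is produced by a second
$2\times2$ block, whose mean has distinct eigenvalues.

The paper is organized as follows. Sect.~2 contains the high energy
asymptotics and the proof of Theorem \ref{T4} i), ii). In Sect.~3 we study
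combs and prove Theorem \ref{T4} iii). In Sect.~4 we construct the potentials
and prove Theorems \ref{T1}, \ref{T2} and Corollary \ref{C3}. An elementary
lemma on matrix pencils is placed in the Appendix.

\section{Spectral asymptotics}

Let $\lambda_1(k)\le\lambda_2(k)\le\dots$ be the eigenvalues of the operator
$\mL(k)$ given by $\mL$ on $[0,T]$ with the conditions $y(T)=e^{ikT}y(0)$,
$y'(T)=e^{ikT}y'(0)$, $k\in\R$. The set $\sigma(V)$ is the union of their
ranges. For $\nu=\pi n/T$, $n\in\N$, put
\[
\Lambda^-(\nu)=\max_k\lambda_{Nn}(k),\qquad
\Lambda^+(\nu)=\min_k\lambda_{Nn+1}(k).
\]
These numbers depend continuously on $V\in\mH_N(T)$. If
$\Lambda^-(\nu)<\Lambda^+(\nu)$, then they are the endpoints of a gap.

For $N\times N$ matrices $A=A^*$ and $B$ let $p_1(s)\le\dots\le p_{2N}(s)$ be
the eigenvalues of
\begin{equation}\label{pencil}
P(s)=\begin{pmatrix}A+s&B\\B^*&A-s\end{pmatrix},\qquad s\in\R,
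\end{equation}
and put $\mu^-(A,B)=\max_sp_N(s)$, $\mu^+(A,B)=\min_sp_{N+1}(s)$. We write
$|B|$ for the operator norm. The next lemma is a Lyapunov--Schmidt reduction of
the kind used in [KM].

\begin{lemma}\label{L21}
For given $N,T,R$ there is a constant $C$ with the following property. If
$\|V\|\le R$ and $\nu\in\frac\pi T\N$, $\nu\ge C$, then
\begin{equation}\label{edges}
|\Lambda^\pm(\nu)-\nu^2-\mu^\pm(V^0,\hat V(\nu))|\le C/\nu .
\end{equation}
Moreover, the interval $[\Lambda^+(\nu),\Lambda^-(\nu+\pi/T)]$ lies in
$\sigma(V)$ and has length at least $\nu/C$.
\end{lemma}

\begin{proof}
By scaling we may take $T=1$. Let $k=\pi n+\kappa$ with $|\kappa|\le\pi/2$. The
free eigenfunctions are $e^{i(\pi m+\kappa)t}$, $m\equiv n\pmod2$, multiplied
by constant vectors. Let $\Pi$ project onto those with $m=\pm n$, and let
$\Pi'=1-\Pi$. If $n$ is large and $|\lambda-\nu^2|\le2\pi^2n$, then
\[
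|(\pi m+\kappa)^2-\lambda|\ge c|m^2-n^2|,\qquad m\ne\pm n .
\]
Hence the free resolvent $R_0$ on the range of $\Pi'$ has norm $O(1/n)$ from
$L^2$ to $L^\infty$. Thus $\|VR_0\|=O(1/n)$, and also $\|V\Pi\|=O(1)$.

It follows that $\Pi'(\mL(k)-\lambda)\Pi'$ is invertible, and stays so when $V$
is replaced by $\theta V$, $0\le\theta\le1$. Therefore it has $N(n-1)$ negative
eigenvalues, as for $V=0$. Its Schur complement in $\mL(k)-\lambda$ equals
\begin{equation}\label{schur}
\nu^2+\kappa^2-\lambda+P(2\nu\kappa)+\Theta,\qquad
\Theta=-\Pi VR_0V\Pi+O(n^{-2})=O(1/n),
\end{equation}
where $P$ is given by \eqref{pencil} with $A=V^0$, $B=\hat V(\nu)$. The number
of eigenvalues of $\mL(k)$ below $\lambda$ is $N(n-1)$ plus the number of
negative eigenvalues of this matrix. Consequently
\begin{equation}\label{cluster}
\lambda_{N(n-1)+l}(k)=\nu^2+\kappa^2+p_l(2\nu\kappa)+O(1/n),\qquad l=1,\dots,2N.
\end{equation}

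Modulo $2\pi$, every $k$ has the above form for all $n$ of one parity. So for
large $l$ the function $\lambda_l$ differs by $O(1)$ from its value at $V=0$.
At $V=0$ the functions $\lambda_l$ with $Nn<l\le N(n+1)$ coincide and have the
range $[\pi^2n^2,\pi^2(n+1)^2]$. This proves the last assertion. It also shows
that $\Lambda^\pm(\nu)$ are attained at points where $\nu\kappa=O(1)$. There
$\kappa^2=O(n^{-2})$, and \eqref{cluster} gives \eqref{edges}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T4} i), ii).} By Lemma \ref{L21}, for large
$j$ we have $\gamma_j=(\Lambda^-(\nu_j),\Lambda^+(\nu_j))$ with strictly
increasing $\nu_j\in\frac\pi T\N$. Since $\hat V(\nu)\to0$, Lemma \ref{LA} i)
shows that the eigenvalues of $V^0$ are symmetric about $a$. Then Lemma
\ref{LA} ii) gives
\[
r_j=O(|\hat V(\nu_j)|+1/\nu_j),\qquad d_j=O(|\hat V(\nu_j)|^2+1/\nu_j),
\]
and the term $|\hat V(\nu_j)|^2$ is absent if $V^0=aI$. Parseval's identity now
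yields i) and the first statement of ii).

Let $V$ be real and let the eigenvalues of $V^0$ be distinct. We may assume
that $T=1$ and that $V^0$ is diagonal. Let $\nu\kappa=O(1)$ and
$\lambda=\nu^2+O(1)$. Replacing the denominators in $R_0$ by $\pi^2(m^2-n^2)$
changes each of them by a factor $1+O(1/n)$. So in \eqref{schur} we have
$\Theta=\Theta_0+O(n^{-2})$, where $\Theta_0=O(1/n)$ does not depend on
$\kappa,\lambda$. The diagonal entries of $\Theta_0$ are
\[
-\frac1{4\pi^2}\sum_{m\ne0,\mp n}\frac{b_m}{m(m\pm n)},
\]
where $b_m$ is the squared norm of a column of $\hat V(\pi m)$. Since $V$ is
real, $b_{-m}=b_m$. Combining the terms $m$ and $-m$, we bound these entries by
\[
\theta_n=\frac C{n^2}+C\sum_{m>0,\ m\ne n}\frac{|\hat V(\pi m)|^2}{|m^2-n^2|},
\qquad \sum_n\theta_n<\infty .
\]

Put $\varepsilon_n=|\hat V(\nu)|+1/n$. The extreme values $\Lambda^\pm(\nu)$
are attained where $2\nu\kappa$ is within $C\varepsilon_n$ of an eigenvalue of
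$a-V^0$. At such points exactly two diagonal entries of $P+\Theta_0$ are close
to $a$, and their sum is $2a+O(\theta_n)$. The other diagonal entries stay away
from $a$, half of them on each side. The off-diagonal entries are
$O(\varepsilon_n)$. Hence at all these points
\[
\lambda_{Nn}(k)+\lambda_{Nn+1}(k)=2\nu^2+2a+O(\theta_n+\varepsilon_n^2).
\]
The same relation then holds for $\Lambda^-(\nu)+\Lambda^+(\nu)$, and so
$(d_j)\in\ell^1$. \qed

\section{The conformal mappings}

Consider a set $S=\R\setminus\bigcup g_i$, where the gaps $g_i=(e_i^-,e_i^+)$
have centres $x_i$. We allow $e_i^-=e_i^+$. We call $S$ {\it regular} if the
distances between different gaps are bounded from below and
$\sum(1+x_i^2)|g_i|^2<\infty$.

We recall some standard facts, see [MO], [KK], [EY]. There is a unique
continuous function $v=v_S\ge0$ on $\C$ which is harmonic outside $S$, vanishes
on $S$ and equals $|\Im z|+O(1)$. It increases when $S$ decreases. The function
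\begin{equation}\label{kz}
k(z)=z+\frac1\pi\int_\R\frac{v(t)\,dt}{t-z}
\end{equation}
maps $\C_+$ conformally onto a comb
\begin{equation}\label{comb}
W=\C_+\setminus\bigcup_i(u_i,u_i+ih_i].
\end{equation}
It maps $\overline{g_i}$ onto the $i$-th slit, and $k'\ge1$ in the interior of
$S$. We call $u_i$ the positions and $h_i$ the heights. Conversely, every comb
with uniformly separated positions and $\sum(1+u_i^2)h_i^2<\infty$ arises in
this way from a unique set $S$. On a gap we have (see also [CK1, Theorem 1.6])
\begin{equation}\label{gapid}
v=v_i^0(1+Y_i),\quad v_i^0(x)=|(x-e_i^-)(x-e_i^+)|^{1/2},\quad
Y_i(x)=\frac1\pi\int_{\R\setminus g_i}\frac{v(t)\,dt}{v_i^0(t)|t-x|}.
\end{equation}
The statements about $v$ remain valid, without the summability condition, if
the gaps are separated and have bounded lengths. Put
\[
Q_m=Q_m(S)=\frac1\pi\int_\R t^mv(t)\,dt,\qquad m=0,1 .
\]

Let $\Sigma$ be a band set which has finitely many gaps or satisfies
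\eqref{type}, and let $E\le\lambda_0$. Then $S=\{z\in\R:E+z^2\in\Sigma\}$ is
regular and $M_\Sigma(E+z^2)=v_S(z)$. From \eqref{kz} we get
$v_S(iy)=y+(Q_0+o(1))/y$, and therefore
\begin{equation}\label{aQ}
a_\Sigma=E+2Q_0(S).
\end{equation}

We use the following known results.

\medskip\noindent{\bf Theorem (Marchenko--Ostrovskii, Misyura).} {\it Let $S$
be a regular set with $u_i\in\frac\pi T\Z$ for all $i$, and let $E\in\R$.

\noindent i) If $S=-S$, then $\{E+z^2:z\in S\}$ is the spectrum of a scalar
potential in $\mH_1(T)$ with mean value $E+2Q_0(S)$.

\noindent ii) In general, $S$ is the spectrum of a Dirac operator
\[
D=J\frac d{dt}+Q,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
Q=\begin{pmatrix}q_1&q_2\\q_2&-q_1\end{pmatrix},
\]
with real $T$-periodic $q_1,q_2\in H^1_{loc}(\R)$.}

\medskip
Part i) is in [MO]; a gap containing $0$ only amounts to a change of $E$.
Part ii) is in [Mi], see also [K2] and, for the smoothness, [DM]. Since
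$JQ+QJ=0$, in case ii) we obtain
\begin{equation}\label{square}
\{E+z^2:z\in S\}=\sigma(E+D^2)=\sigma(V),\qquad V=E+Q^2+JQ'\in\mH_2(T),
\end{equation}
and this $V$ is real.

We say that a family of combs with a common index set is {\it bounded} if there
are numbers $\delta>0$, $C$, $U_i$, $H_i$ such that all its members satisfy
\[
|u_i-u_l|\ge\delta\quad(i\ne l),\qquad |u_i-U_i|\le C,\qquad h_i\le H_i,\qquad
\sum(1+U_i^2)H_i^2<\infty .
\]
For example, the sets whose gaps lie in the corresponding gaps of a fixed
regular set form a bounded family. This follows from the monotonicity of $v$,
the bound $k'\ge1$ and \eqref{kz}, \eqref{gapid}.

\begin{lemma}\label{L31}
In a bounded family all the sets $S$ are regular, and the following holds.

\noindent i) Uniformly in the family, as $|U_i|\to\infty$,
\begin{equation}\label{asym}
(e_i^\pm)^2=u_i^2+2Q_0+\frac{2Q_1}{u_i}\pm2u_ih_i+o(1/|u_i|).
\end{equation}

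\noindent ii) For a sequence in the family, coordinatewise convergence of
$(u_i,h_i)$ is equivalent to that of $(e_i^-,e_i^+)$. The limits correspond to
each other, and $Q_0,Q_1$ converge to their values for the limit comb.
\end{lemma}

\begin{proof}
i) Let $H=\sup H_i$. By the maximum principle, $v(z)\le\Im z+H$ in $\C_+$. The
rectangle $u_i<\Re k<u_i+\delta$, $0<\Im k<H+1$ lies in $W$. There the harmonic
function $\Im z(k)$ is nonnegative, and it is at least $1$ on the upper side.
So it is not less than
\[
\sin\frac{\pi(\Re k-u_i)}\delta\,
\frac{\sinh(\pi\Im k/\delta)}{\sinh(\pi(H+1)/\delta)} .
\]
Comparing the normal derivatives on the lower side, we see that this side comes
from an interval of length at least $2/\sinh(\pi(H+1)/\delta)$. Thus the gaps
are uniformly separated.

By \eqref{gapid}, $|g_i|\le2h_i$ and $\int_{g_i}v\le2H_i^2$. Hence $Y_i$ and
its first two derivatives are uniformly bounded on $g_i$. The function $v_i^0$
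is even about $x_i$, so the real part of \eqref{kz} at $x_i$ gives
\begin{equation}\label{ux}
u_i=x_i+\frac1\pi\int_{\R\setminus g_i}\frac{v(t)\,dt}{t-x_i}
+O\bigl(|g_i|^2\max_{g_i}|Y_i'|\bigr).
\end{equation}
In particular $|u_i-x_i|\le C$. So $S$ is regular, and the integrals
$\int_{g_i}(1+t^2)v$ have a summable majorant common to the whole family.
Splitting the integral in \eqref{gapid} at $|t|=|x_i|/2$, we get
$|Y_i|+|Y_i'|=O(x_i^{-2})$. Thus $2h_i=|g_i|(1+O(x_i^{-2}))$, where
$h_i=o(1/|x_i|)$.

Now substitute into \eqref{ux} the identity
\[
\frac1{t-x}=-\frac1x-\frac t{x^2}+\frac{t^2}{x^2(t-x)} .
\]
The common majorant and the separation show that
$\int_{\R\setminus g_i}t^2v(t)(t-x_i)^{-1}dt\to0$ uniformly. Hence
$u_i=x_i-Q_0/x_i-Q_1/x_i^2+o(x_i^{-2})$, and so
\[
e_i^\pm=u_i+\frac{Q_0}{u_i}+\frac{Q_1}{u_i^2}\pm h_i+o(u_i^{-2}).
\]
Squaring gives \eqref{asym}.

ii) By the bounds above, every sequence has a subsequence along which all
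$e_i^\pm$ converge and all $Y_i,Y_i'$ converge uniformly. Then $v$ converges
uniformly on $\C$, and also in $L^1(\R,(1+t^2)dt)$. The limit has the
properties which define $v_S$ for the limit set $S$. The numbers $Q_0,Q_1$,
$h_i=\max_{g_i}v$ and $u_i=\Re k(x_i)$ converge to their values for $S$. Since
the set and the comb determine each other, ii) follows.
\end{proof}

The following comparison principle implies that, for fixed positions, a comb is
determined by $Q_0$ and the left endpoints of all gaps but one.

\begin{lemma}\label{L32}
Let the combs of two regular sets $S,\tilde S$ have the same positions and
heights $h\ne\tilde h$. If $Q_0(S)\le Q_0(\tilde S)$, then there is an index
$i$ such that
\[
h_i<\tilde h_i\qquad\text{and}\qquad e_i^->\tilde e_i^- .
\]
\end{lemma}

\begin{proof}
Let $K$ be the mapping \eqref{kz} for the comb with the heights
$\max(h_i,\tilde h_i)$. Denote its gaps by $G_i=(\alpha_i,\beta_i)$ and its
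constant $Q_0$ by $\hat Q$. The function $\phi=k^{-1}\circ K$ maps $\C_+$ into
itself. It is real on $\R$ outside the gaps $G_i$ with $h_i<\tilde h_i$.
Comparing the expansions at infinity, we get
\[
\phi(\zeta)=\zeta+\int\frac{dm(t)}{t-\zeta},\qquad m(\R)=\hat Q-Q_0(S),\qquad
\phi(\alpha_i)=e_i^- ,
\]
where $dm=\frac1\pi\Im\phi\,dt\ge0$ is carried by these gaps. In the same way
$\tilde k^{-1}\circ K$ defines a measure $\tilde m$, carried by the gaps $G_i$
with $\tilde h_i<h_i$. The signed measure $\tau=\tilde m-m$ is not zero, and
\[
\tau(\R)=Q_0(S)-Q_0(\tilde S),\qquad
\int\frac{d\tau(t)}{t-\alpha_i}=\tilde e_i^--e_i^- .
\]
The integrals $\int|t-\alpha_i|^{-1}d|\tau|$ are bounded uniformly in $i$.
Indeed, the gaps other than $G_i$ give a bounded contribution by separation. On
$G_i$ the integrand in the last formula has constant sign, and the total
$\tilde e_i^--e_i^-$ is bounded.

Let $\mathcal A=\{i:h_i<\tilde h_i\}$. Since $\sum|G_i|<\infty$, we can define
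\[
f(t)=\prod_{i\in\mathcal A}\frac{t-\beta_i}{t-\alpha_i}
=1-\sum_{i\in\mathcal A}\frac{w_i}{t-\alpha_i},\qquad w_i>0,\quad
\sum w_i<\infty .
\]
This function is negative on the gaps $G_i$, $i\in\mathcal A$, where
$\tau\le0$. It is positive on the other gaps, where $\tau\ge0$. Therefore
\[
0<\int f\,d\tau=Q_0(S)-Q_0(\tilde S)+\sum_{i\in\mathcal A}w_i(e_i^--\tilde e_i^-),
\]
and the lemma follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T4} iii).} The potential $V\oplus\overline V$
has the same spectrum and the same $a$ as $V$, and a constant unitary
transformation makes it real. So we may assume that $V$ is real. Let
$S=\{z\in\R:\lambda_0+z^2\in\Sigma\}$. This set is regular by i).

We use the averaged quasimomentum $w$ from [CK1, Theorems 1.4, 1.6]. After a
shift and a scaling, these theorems state the following. The function $w$ is
analytic in $\C_+$ and has the form \eqref{kz} with $v=\Im w$. Here $v$ is
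continuous, nonnegative and bounded on $\R$, and its symmetric extension is
harmonic in $\C\setminus S$. On each gap $\Re w$ is a constant from
$\frac\pi{NT}\Z$. Finally,
\[
\frac2\pi\int_\R v(t)\,dt=a-\lambda_0 .
\]

The function $v-v_S$ is bounded and harmonic in $\C\setminus S$, and it is
nonnegative on $S$. Hence $v\ge v_S$, and \eqref{aQ} gives $a\ge a_\Sigma$. If
equality holds, then $v=v_S$. So $w$ is the comb mapping of $S$, and all
positions lie in $\frac\pi{NT}\Z$. By the Marchenko--Ostrovskii theorem,
$\Sigma$ is a scalar spectrum. \qed

\section{Construction of the potentials}

In this section $\Sigma$ has type $(\omega,a)$ with $a>a_\Sigma$, or it has
finitely many gaps. In the second case we take $\omega=1$ and any
$a>a_\Sigma$, and all statements about large $j$ are to be ignored. All the
potentials below have periods in $\frac\pi\omega\N$. For large $j$ put
\[
\rho_j=r_j+|d_j|+\nu_j^{-2/3},\qquad
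\Gamma_j=(\nu_j^2+a-\rho_j,\ \nu_j^2+a+\rho_j)\supset\overline{\gamma_j}.
\]
Then $(\rho_j)\in\ell^2$. By \eqref{type} we can fix $K>0$ such that
\begin{equation}\label{J}
\sum_{j\in\cJ}(|d_j|+1/\nu_j)<\infty,\qquad\text{where}\quad
\cJ=\{j:|d_j|>K/\nu_j\}.
\end{equation}
If $d_j=O(1/\nu_j)$, we choose $K$ so that $\cJ$ is empty.

Fix $E<\lambda_0$ and let $S_0=\{z\in\R:E+z^2\in\Sigma\}$. This set has a
central gap $g_0$, and gaps $g_j\subset\R_+$ and $g_{-j}=-g_j$ which correspond
to $\gamma_j$. The {\it image} of a gap always means its image under
$z\mapsto E+z^2$. By \eqref{aQ},
\[
Q_0(S_0)<Q^*:=(a-E)/2 .
\]
We shall modify $S_0$ in three steps.

\medskip\noindent{\bf Enlarging the gaps.} Suppose that for all large $j$ we
are given intervals containing $g_j$ and $g_{-j}$, with images in $\Gamma_j$.
Replace $g_{\pm j}$ by these intervals for $j\ge j_0$, and enlarge the finitely
many remaining gaps slightly. By Lemma \ref{L31} ii), the new set $S_1$
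satisfies $Q_0(S_1)<Q^*$, provided that $j_0$ is large and the slight
enlargements are small enough.

\medskip\noindent{\bf Adding gaps.} For large $m$ the intervals
$A_m=(\omega(m+\frac13),\omega(m+\frac23))$ are uniformly separated from the
gaps of $S_1$ and from their reflections.

\begin{lemma}\label{L41}
Let $X$ be large. By removing from $S_1$ finitely many intervals $A_m$,
$m\ge X$, the last one possibly only in part, we can obtain a set $S^*$ with
$Q_0(S^*)=Q^*$. Moreover, $Q_1(S^*)\to+\infty$ as $X\to\infty$. If $S_1$ is
symmetric, then by removing $\pm A_m$ instead we can obtain a symmetric set
$S^*$ with $Q_0(S^*)=Q^*$.
\end{lemma}

\begin{proof}
By \eqref{gapid}, a gap $g$ contributes at least $|g|^2/8$ to $Q_0$. So if we
open the gaps $A_X,A_{X+1},\dots$ continuously one after another, then $Q_0$
grows to infinity. It varies continuously by Lemma \ref{L31} ii), and thus
takes the value $Q^*$. The symmetric case is the same.

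Let $v_X$ be the function $v$ for $S_1\setminus\bigcup_{m\ge X}A_m$. Then
$v_{S_1}\le v_{S^*}\le v_X$, and $v_X$ decreases to $v_{S_1}$ as $X\to\infty$.
By \eqref{gapid} and monotonicity, $v_X\le C|g|$ on each gap $g$ of $S_1$, with
$C$ independent of $X$. Hence the old gaps contribute $Q_0(S_1)+o(1)$ to
$Q_0(S^*)$, and $O(1)$ to $Q_1(S^*)$. The new gaps therefore contribute at
least $\omega X(Q^*-Q_0(S_1)-o(1))$ to $Q_1(S^*)$.
\end{proof}

\noindent{\bf Moving the slits.} Let $u_i^*,h_i^*$ describe the comb of $S^*$.
By \eqref{gapid} and \eqref{asym}, we have $h^*_{\pm j}=O(\rho_j/\nu_j)$ and
$u^*_{\pm j}=\pm\nu_j+O(1/\nu_j)$. For large $p\in\N$ define new positions
$u^{(p)}_i$ as follows. If $j>p$, put $u^{(p)}_{\pm j}=\pm\nu_j$. For the
finitely many other indices, including those of the added gaps, choose
\[
u_i^{(p)}\in\omega\mathbb Q,\qquad |u_i^{(p)}-u_i^*|\le p^{-1}(1+|u_i^*|)^{-2}.
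\]
This is the usual approximation by rational harmonic measures, compare [To].
All the $u_i^{(p)}$ lie in $\frac\pi T\Z$ for some $T\in\frac\pi\omega\N$
depending on $p$.

Consider a bounded family of combs with positions $u^*$ or $u^{(p)}$ and with
$h_{\pm j}=O(\rho_j/\nu_j)$ uniformly. By \eqref{asym}, the image of the gap
with index $i=\pm j$ has centre $m_i$ and half-length $l_i$ given by
\begin{equation}\label{ml}
m_i=E+u_i^2+2Q_0+\frac{2Q_1}{u_i}+o(1/\nu_j),\qquad
l_i=2\nu_jh_i+o(1/\nu_j),
\end{equation}
uniformly in the family as $j\to\infty$.

We first construct a scalar potential whose spectrum lies inside $\Sigma$.

\begin{lemma}\label{L42}
There is a real scalar periodic potential $q$ with mean value $a$ such that
$\sigma(q)$ lies in the interior of $\Sigma$ and
$|\hat q(\nu_j)|=\rho_j+O(1/\nu_j)$.
\end{lemma}

\begin{proof}
Enlarge all gaps of $S_0$ on both sides, keeping the symmetry, so that the
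images for $j\ge j_0$ are $\Gamma_j$. Take a symmetric $S^*$ from Lemma
\ref{L41}. Let $S^{(p)}$ be the set with symmetric positions $u^{(p)}$ and the
heights $h^*$. Replace $E$ by $E_p=a-2Q_0(S^{(p)})$, which tends to $E$ by Lemma
\ref{L31} ii). The Marchenko--Ostrovskii theorem gives a potential $q_p$ with
mean value $a$ and spectrum $\{E_p+z^2:z\in S^{(p)}\}$.

Here $Q_1=0$. Comparing \eqref{ml} for $S^{(p)}$ and for $S^*$, we see that
$q_p$ has a gap with endpoints $\nu_j^2+a\pm\rho_j+O(1/\nu_j)$, uniformly in
$p$. This gap contains $\overline{\gamma_j}$ for all $j$ beyond a bound
independent of $p$. The remaining $\overline{\gamma_j}$ and the half-line
$(-\infty,\lambda_0]$ do not meet $\sigma(q_p)$ for large $p$, by Lemma
\ref{L31} ii). Take $q=q_p$ for such $p$. The formula for $\hat q(\nu_j)$
follows from Lemma \ref{L21}, since $\mu^\pm(a,B)=a\pm|B|$ for $N=1$.
\end{proof}

We shall twice use the following fact. Let $F_i$ be continuous functions on a
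countable product of intervals $[0,H_i]$, with the product topology. Then there
is a point $h$ such that for all $i$
\begin{equation}\label{fix}
h_i>0\ \Rightarrow\ F_i(h)\ge0,\qquad\qquad h_i<H_i\ \Rightarrow\ F_i(h)\le0 .
\end{equation}
Indeed, apply the Schauder--Tychonoff theorem to the map which sends $h_i$ to
the point of $[0,H_i]$ nearest to $h_i+F_i(h)$.

For $j\in\cJ$ define
\[
I_j=[c_j-r_j-1,\ c_j-r_j]\ \text{ if }d_j>0,\qquad
I_j=[c_j+r_j,\ c_j+r_j+1]\ \text{ if }d_j<0 .
\]

\begin{lemma}\label{L43}
There are a real periodic $2\times2$ potential $V_1$ and a number $j_3$ such
that $\sigma(V_1)\subset\Sigma$, and $I_j\subset\sigma(V_1)$ for all $j\in\cJ$
with $j\ge j_3$.
\end{lemma}

\begin{proof}
Let $q$ be given by Lemma \ref{L42} and let $T$ be its period. Let $C_1$ be the
constant of Lemma \ref{L21} for $N=2$ and $R=\|qI_2\|+1$. Choose $j_1$ such
that for $j\ge j_1$
\begin{equation}\label{margin}
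\nu_j\ge C_1,\qquad |\hat q(\nu_j)|\ge r_j+|d_j|+\tfrac12\nu_j^{-2/3},\qquad
C_1/\nu_j<\tfrac14\nu_j^{-2/3}.
\end{equation}
There is $\varepsilon\in(0,1)$ such that $\sigma(V)$ misses
$(-\infty,\lambda_0]$ and all $\overline{\gamma_j}$, $j<j_1$, whenever
$V\in\mH_2(T)$ and $\|V-qI_2\|<\varepsilon$.

Let $j_1\le j_2\le j_3$ and $b>0$. Let $\tilde q$ be $q$ with the harmonics
$e^{\pm2i\nu_jt}$, $j\ge j_2$, deleted. Consider the real potential
\[
V(t)=\tilde q(t)I_2+b\sigma_3+2\sum_{j\ge j_2}B_j\cos2\nu_jt,\qquad
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Call $j$ active if $j\in\cJ$ and $j\ge j_3$. If $j$ is not active, put
$B_j=|\hat q(\nu_j)|\sigma_1$. If $j$ is active, put
\[
B_j=\xi_j\sigma_1+\eta_jP_j,\qquad
\eta_j^2=4r_j^2+8b(|d_j|+C_1/\nu_j),\qquad 0\le\xi_j\le\eta_j ,
\]
where $P_j=\diag(0,1)$ for $d_j>0$ and $P_j=\diag(1,0)$ for $d_j<0$. By
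\eqref{J}, $\sum\eta_j^2<\infty$. Choose first $j_2$ large, then
$b<\frac14\nu_{j_2}^{-2/3}$ small, and then $j_3$ large. In this way we ensure
$\|V-qI_2\|<\varepsilon$ for all values of the $\xi_j$.

For $j_1\le j<j_2$ the numbers $\mu^\pm(V^0,\hat V(\nu_j))$ differ from
$a\pm|\hat q(\nu_j)|$ by at most $b$. For inactive $j\ge j_2$ they are equal to
$a\pm|\hat q(\nu_j)|$, by Lemma \ref{LA} iii). In both cases \eqref{edges} and
\eqref{margin} show that $\gamma_j$ lies in a gap of $V$.

Now let $j$ be active with $d_j>0$. By \eqref{edges} and Lemma \ref{LA} iii),
\[
\Lambda^\pm(\nu_j)=\nu_j^2+a\pm\xi_j+t_j^\pm,\qquad
\Bigl|t_j^\pm-\frac{\eta_j^2}{4b}\Bigr|\le\frac{C_1}{\nu_j}+O(\eta_j^3).
\]
If $j_3$ is large, this gives $d_j<t_j^\pm<\eta_j^2/b<\eta_j/2$. Put
\[
F_j=\Lambda^-(\nu_j)-(c_j-r_j)=t_j^--\xi_j-d_j+r_j .
\]
Then $F_j>0$ when $\xi_j=0$. Also $F_j<0$ when $\xi_j=\eta_j$, because
$\eta_j\ge2r_j$. If $F_j=0$, then $\xi_j>r_j$, and hence
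$\Lambda^+(\nu_j)>c_j+r_j$. For $d_j<0$ the symmetric statements hold with
$F_j=c_j+r_j-\Lambda^+(\nu_j)$.

The $F_j$ are continuous functions of $(\xi_j)$. By \eqref{fix} there is a
point at which all of them vanish. Let $V_1$ be the corresponding potential.
For each active $j$ it has a gap containing $\gamma_j$, and this gap has the
same endpoint as $\gamma_j$ on the side of $I_j$. Thus
$\sigma(V_1)\subset\Sigma$. The last assertion of Lemma \ref{L21} gives
$I_j\subset\sigma(V_1)$, if $j_3$ is large enough.
\end{proof}

The next lemma is the central step.

\begin{lemma}\label{L44}
For every $j_3$ there is a real periodic $2\times2$ potential $V_2$ such that
\[
\sigma(V_2)\subset\Sigma,\qquad
\Sigma\setminus\sigma(V_2)\subset\bigcup_{j\in\cJ,\ j\ge j_3}I_j .
\]
\end{lemma}

\begin{proof}
{\it The set $S^*$.} Take a large $j_0\ge j_3$, with $\rho_j<1/4$ for
$j\ge j_0$. For $j\in\cJ$, $j\ge j_0$, call the index $j$ {\it loose} if
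$d_j>0$, and call the index $-j$ loose if $d_j<0$. All other indices $0,\pm j$
are {\it tight}. Thus
\begin{equation}\label{tight}
\pm d_j\le K/\nu_j\qquad\text{if $\pm j$ is tight and }j\ge j_0 .
\end{equation}

Enlarge each loose gap so that its image is $\Gamma_j$. For each tight gap keep
the left endpoint and move the right endpoint to the right. For $j\ge j_0$ move
it so that the image becomes longer by $1/\nu_j$. For the other gaps move it
only slightly, so that the images of gaps with different $|i|$ have disjoint
closures. Then use Lemma \ref{L41} to add gaps on the positive half-line. We
obtain a set $S^*$ with
\[
Q_0(S^*)=Q^*,\qquad 2Q_1(S^*)>K+1 .
\]
Denote the left endpoints of its gaps by $e_i^*$. Let $\circ$ be the index of
the first added gap.

\smallskip
{\it The fixed point.} We let the heights $h_i$ vary in $[0,H_i]$ for tight $i$
and for $i=\circ$. The other heights stay equal to $h_i^*$. We take
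$H_{\pm j}=h^*_{\pm j}+\rho_j/\nu_j$ for $j\ge j_0$, and $H_i=h_i^*+1$ for the
remaining variable heights. The combs with these heights and with positions
$u^*$ or $u^{(p)}$ form a bounded family. Put
\[
F_i=e_i^--e_i^*\quad\text{for tight }i,\qquad F_\circ=Q^*-Q_0 .
\]
These functions are continuous by Lemma \ref{L31} ii). So for the positions
$u^{(p)}$ there are heights $h^{(p)}$ which satisfy \eqref{fix}.

We claim that $h^{(p)}\to h^*$ coordinatewise as $p\to\infty$. Any limit point
$h$ satisfies \eqref{fix} for the positions $u^*$. Suppose that $h\ne h^*$. By
\eqref{fix} for $i=\circ$, one of the following two cases occurs:
\[
h_\circ\ge h_\circ^*\ \text{ and }\ Q_0\le Q^*,\qquad\text{or}\qquad
h_\circ\le h_\circ^*\ \text{ and }\ Q_0\ge Q^* .
\]
In the first case Lemma \ref{L32} gives an index with $h_i<h_i^*$ and
$e_i^->e_i^*$. This index must be tight. Then $h_i<H_i$ and $F_i>0$, contrary
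to \eqref{fix}. In the second case we exchange the two combs. We get a tight
index with $h_i>h_i^*>0$ and $F_i<0$, again contrary to \eqref{fix}. The claim
is proved.

Since $0<h_i^*<H_i$, it follows from \eqref{fix} that each fixed $F_i$ vanishes
at $h^{(p)}$ for large $p$. In particular $Q_0=Q^*$ for large $p$. Moreover,
$Q_1\to Q_1(S^*)$.

\smallskip
{\it The distant gaps.} We show that for tight $i=\pm j$
\begin{equation}\label{side}
0<\pm(m_i-c_j)\le|d_j|+C/\nu_j ,
\end{equation}
whenever both $j$ and $p$ exceed some bound $j_*$. First let $j\le p$. For
$S^*$ the centre of the image is $c_j\pm1/(2\nu_j)$. By \eqref{ml}, $m_i$
differs from it by $o(1)/\nu_j$ as $j,p\to\infty$. Now let $j>p$. Then
$u_i=\pm\nu_j$ and $E+2Q_0=a$, so \eqref{ml} gives
\[
m_i=c_j-d_j\pm2Q_1/\nu_j+o(1/\nu_j).
\]
Together with \eqref{tight} and $2Q_1>K+1$, this proves \eqref{side}.

Consider a tight index $i=j>j_*$, increasing $j_*$ if necessary. If $h_i=0$,
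then the gap is a point with image $m_i>c_j$, and so $F_i>0$. If $h_i=H_i$,
then $l_i\ge2\rho_j-o(1/\nu_j)$. By \eqref{side} we then have
$m_i-l_i<c_j-r_j$, and so $F_i<0$. Both cases contradict \eqref{fix}. Hence
$0<h_i<H_i$ and $F_i=0$. So the image has the left endpoint $c_j-r_j$. Its
centre lies to the right of $c_j$, and therefore it contains $\gamma_j$.

In the same way, for a tight index $i=-j$ the image has the right endpoint
$c_j+r_j$ and contains $\gamma_j$. For a loose index, \eqref{ml} shows that the
image has the endpoints $\nu_j^2+a\pm\rho_j+O(1/\nu_j)$. So it contains
$\gamma_j$ and has length less than $1$.

\smallskip
{\it The spectrum.} For large $p$ the same conclusions hold for the finitely
many indices with $j\le j_*$, because $F_i=0$ for the tight ones and the
endpoints converge to those of $S^*$. Likewise, the central gap has the left
endpoint $-\sqrt{\lambda_0-E}$ and contains $g_0$. Furthermore, for large $p$
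the image of the gap with index $-j$ meets no image of a gap on the positive
half-line other than that with index $j$. This follows from the same
convergence and from \eqref{ml}.

Fix such a $p$, and let $S$ be the corresponding set. Its positions lie in
$\frac\pi T\Z$ for some $T\in\frac\pi\omega\N$. By \eqref{square},
$\{E+z^2:z\in S\}=\sigma(V_2)$ for a real $V_2\in\mH_2(T)$. Since
$S\subset S_0$, we have $\sigma(V_2)\subset\Sigma$.

A point $\lambda\in\Sigma$ is missing from $\sigma(V_2)$ only if both points
$\pm\sqrt{\lambda-E}$ lie in gaps of $S$. Then, for some $j\ge1$, it lies in
the images of both gaps with indices $\pm j$. If both indices are tight, the
intersection of these images is exactly $\gamma_j$, which is impossible. If one
of them is loose, the intersection lies in $\gamma_j\cup I_j$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T1} and Theorem \ref{T2} i), ii).} The
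necessity in Theorem \ref{T1} is contained in Theorem \ref{T4}. If
$\Sigma=\sigma(q)$ for a scalar $q$, take $V=qI_N$. In the other cases take
$q,V_1,V_2$ from Lemmas \ref{L42}--\ref{L44}, with the same $j_3$ in the last
two. These potentials have a common period, their spectra lie in $\Sigma$, and
$\sigma(V_1)\cup\sigma(V_2)=\Sigma$. So for $N\ge4$ the potential
$V_1\oplus V_2\oplus qI_{N-4}$ has spectrum $\Sigma$. If $N_G<\infty$ or
$d_j=O(1/\nu_j)$, then $\cJ$ is empty and $\sigma(V_2)=\Sigma$. In this case we
can take $V_2\oplus qI_{N-2}$ for any $N\ge2$. \qed

\medskip\noindent{\bf Proof of Theorem \ref{T2} iii).} Let $\lambda_0=0$. For
$j\ge j_0$ take gaps with $r_j=1/j$ and $c_j=j^2+1+d_j$, where $d_j=j^{-1/2}$
if $j$ is a power of $2$ and $d_j=1/j$ otherwise. This set has type $(1,1)$. By
Lemma \ref{L31} ii), $a_\Sigma\to0$ as $j_0\to\infty$. So for large $j_0$ it
satisfies condition ii) of Theorem \ref{T1}.

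Suppose that it is the spectrum of a real $V\in\mH_N(T)$ with $N\le3$. By
Theorem \ref{T4}, $c_j=\nu_j^2+a'+d_j'$ with $\nu_j\in\frac\pi T\N$ and
$d_j'\to0$. Then $\nu_j-j\to0$. The differences $\nu_{j+1}-\nu_j$ lie in a
discrete set, so they are eventually equal to $1$. Hence $\nu_j=j$, $a'=1$ and
$d_j'=d_j$ for large $j$. The eigenvalues of $V^0$ are symmetric and $N\le3$,
so they are either all equal or all distinct. By Theorem \ref{T4} ii), either
$d_j=O(1/j)$ or $(d_j)\in\ell^1$. Both are false. \qed

\medskip\noindent{\bf Proof of Corollary \ref{C3}.} We may assume that
$N_G=\infty$. The set $\{z:\lambda_0+z^2\in\Sigma\}$ is regular, so $a_\Sigma$
is finite. Fix $a>a_\Sigma$, and put $s_j=\sqrt{c_j-a}$ for large $j$. Then
$s_{j+1}\ge s_j^3/2$ for large $j$.

Every subinterval of $[1,2]$ of length $5/s_{j+1}$ contains a point
$s_{j+1}/n$, $n\in\N$, and $5/s_{j+1}\le10s_j^{-3}$. So we can choose nested
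closed intervals in $[1,2]$, of lengths $10s_j^{-3}$, such that the $j$-th one
contains a point $s_j/n_j$, $n_j\in\N$. Let $\omega$ be their common point and
put $\nu_j=\omega n_j$. Then $|\nu_j-s_j|\le10s_j^{-2}$, and so
$d_j=s_j^2-\nu_j^2=O(1/\nu_j)$. Now apply Theorem \ref{T2} ii). \qed

\section{Appendix}

Adding a real constant to $A$ adds it to $\mu^\pm(A,B)$. So it is enough to
consider matrices $A$ with zero trace.

\begin{lemma}\label{LA}
Fix $A=A^*$ with $\Tr A=0$, and let $B\to0$.

\noindent i) If the eigenvalues of $A$, counted with multiplicity, are not
symmetric about $0$, then $\mu^-(A,B)-\mu^+(A,B)$ has a positive limit.

\noindent ii) If they are symmetric, then
$\mu^\pm(A,B)=\pm\varsigma(B)+O(|B|^2)$ for some $\varsigma(B)\in[0,|B|]$. For
$A=0$ there is no remainder.

\noindent iii) Let $A=b\sigma_3$ with $b>0$, and let
$B=\xi\sigma_1+\diag(y_1,y_2)$ be real. Then
\[
\mu^\pm(A,B)=\frac{y_2^2-y_1^2}{4b}\pm|\xi|+O(|B|^3).
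\]
For $y_1=y_2=0$ there is no remainder, for any $\xi$.
\end{lemma}

\begin{proof}
i) The numbers $\mu^\pm$ are continuous in $B$. Let $\alpha_l$ be the
eigenvalues of $A$, and suppose that $\mu^-(A,0)\le\mu\le\mu^+(A,0)$ for some
$\mu$. Then for all but finitely many $s$, exactly $N$ of the numbers
$\alpha_l\pm s$ are below $\mu$. This means that
$\#\{l:\alpha_l-\mu<-s\}=\#\{l:\alpha_l-\mu>s\}$. So the $\alpha_l$ are
symmetric about $\mu$, and $\mu=0$ because $\Tr A=0$.

ii) For $B=0$ the eigenvalues of $P(s)$ are $\pm(\alpha_l+s)$. If
$|\alpha_l+s|>3|B|$ for all $l$, then $p_N(s)<-2|B|$ and $p_{N+1}(s)>2|B|$.

Now let $|\alpha+s|\le3|B|$ for an eigenvalue $\alpha$. Up to $O(|B|^2)$, the
small eigenvalues of $P(s)$ are those of its compression to
$\ker(A-\alpha)\oplus\ker(A+\alpha)$. This compression is
\[
\begin{pmatrix}\alpha+s&B_\alpha\\B_\alpha^*&-\alpha-s\end{pmatrix},
\]
where $B_\alpha$ is a square block of $B$. Its eigenvalues are
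$\pm\sqrt{(\alpha+s)^2+\varsigma^2}$, where $\varsigma$ runs over the singular
values of $B_\alpha$. The other eigenvalues of $P(s)$ stay away from $0$, half
of them on each side. So ii) holds with $\varsigma(B)$ equal to the least
singular value of all the blocks $B_\alpha$. For $A=0$ the compression is
$P(s)$ itself.

iii) As in ii), the extreme values are attained where $|s\pm b|\le3|B|$. Let
$|s+b|\le3|B|$. The second and third diagonal entries of $P(s)$ are
$-2b+O(|B|)$ and $2b+O(|B|)$. Eliminating these two coordinates, we find that
up to $O(|B|^3)$ the numbers $p_2(s),p_3(s)$ are the eigenvalues of
\[
\begin{pmatrix}s+b-\dfrac{y_1^2}{2b}&\xi\\[2mm]
\xi&-s-b+\dfrac{y_2^2}{2b}\end{pmatrix}.
\]
Their half-sum is $(y_2^2-y_1^2)/(4b)$, and the least value of their
half-difference is $|\xi|$. Near $s=b$ the computation gives the same two
numbers. If $y_1=y_2=0$, then $P(s)$ splits into two $2\times2$ blocks, and its
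eigenvalues are $\pm\sqrt{(s+b)^2+\xi^2}$ and $\pm\sqrt{(s-b)^2+\xi^2}$.
\end{proof}

\bigskip\noindent{\bf References}
\medskip
{\parindent0pt\parskip3pt

[Ca] Carlson, R.: A spectral transform for the matrix Hill's equation. Rocky
Mountain J. Math. 34 (2004), 869--895.

[CK1] Chelkak, D., Korotyaev, E.: Spectral estimates for Schr\"odinger operator
with periodic matrix potentials on the real line. Int. Math. Res. Not. 2006;
arXiv:math/0508568.

[CK2] Chelkak, D., Korotyaev, E.: Weyl--Titchmarsh functions of vector-valued
Sturm--Liouville operators on the unit interval. J. Funct. Anal. 257 (2009),
1546--1588.

[CGHL] Clark, S., Gesztesy, F., Holden, H., Levitan, B.: Borg-type theorems for
matrix-valued Schr\"odinger operators. J. Differential Equations 167 (2000),
181--210.

[DM] Djakov, P., Mityagin, B.: Instability zones of a periodic 1D Dirac
operator and smoothness of its potential. Comm. Math. Phys. 259 (2005),
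139--183.

[EL] Eichinger, B., Luki\'c, M.: Stahl--Totik regularity for continuum
Schr\"odinger operators. arXiv:2001.00875.

[EY] Eremenko, A., Yuditskii, P.: Comb functions. Contemp. Math. 578 (2012),
99--118.

[GT] Garnett, J., Trubowitz, E.: Gaps and bands of one dimensional periodic
Schr\"odinger operators. Comment. Math. Helv. 59 (1984), 258--312.

[GS] Gesztesy, F., Sakhnovich, L.: A class of matrix-valued Schr\"odinger
operators with prescribed finite-band spectra. Oper. Theory Adv. Appl. 143
(2003), 213--253.

[KM] Kappeler, T., Mityagin, B.: Estimates for periodic and Dirichlet
eigenvalues of the Schr\"odinger operator. SIAM J. Math. Anal. 33 (2001),
113--152.

[KK] Kargaev, P., Korotyaev, E.: Effective masses and conformal mappings. Comm.
Math. Phys. 169 (1995), 597--625.

[K1] Korotyaev, E.: Inverse problem and the trace formula for the Hill
operator, II. Math. Z. 231 (1999), 345--368.

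[K2] Korotyaev, E.: Marchenko--Ostrovki mapping for periodic Zakharov--Shabat
systems. J. Differential Equations 175 (2001), 244--274.

[KZ] Korotyaev, E., Zhang, Z.: Inverse problems for ZS operators and their
isomorphisms, II. arXiv:2611.28652.

[MV] Maksudov, F., Veliev, O.: Spectral analysis of differential operators with
periodic matrix coefficients. Differential Equations 25 (1989), 271--277.

[MO] Marchenko, V., Ostrovskii, I.: A characterization of the spectrum of the
Hill operator. Math. USSR Sb. 26 (1975), 493--554.

[Mi] Misyura, T.: Properties of the spectra of periodic and anti-periodic
boundary value problems generated by Dirac operators, I, II (Russian). Teor.
Funktsii Funktsional. Anal. i Prilozhen. 30 (1978), 90--101; 31 (1979),
102--109.

[To] Totik, V.: Polynomial inverse images and polynomial inequalities. Acta
Math. 187 (2001), 139--160.

[Ve] Veliev, O.: On the differential operators with periodic matrix
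coefficients. Abstr. Appl. Anal. 2009, Art. ID 934905.

[YS] Yakubovich, V., Starzhinskii, V.: Linear differential equations with
periodic coefficients, 1, 2. Wiley, New York, 1975.
\par}

\end{document}
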